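\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathcal Q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fw}{\mathfrak w}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wt}{\widetilde}
\newcommand{\pF}{{\perp\F}}

\begin{document}

\title{\bf Isoparametric Submanifolds in Complex and Quaternionic Hyperbolic Spaces and Their Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Liu and Yang proved that isoparametric submanifolds of real hyperbolic spaces have ancient mean curvature flows, and found the limits of these flows. Their proof rests on a structure theorem of Wu. We prove the corresponding structure theorem for complex and quaternionic hyperbolic spaces: isoparametric submanifolds of arbitrary codimension are classified in terms of isoparametric submanifolds of spheres. They are not assumed to be complete, homogeneous or curvature-adapted. It follows that their mean curvature flows are ancient, and we determine the limits at both ends.
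\end{abstract}

\section{Introduction}

A family of immersions $f(\cdot,t)$ of a manifold $M$ in a Riemannian manifold is a {\it mean curvature flow} (MCF) if $\partial f/\partial t$ equals the mean curvature vector of $f(\cdot,t)$. The flow is {\it ancient} if it is defined for all negative times. Many explicit ancient flows of high codimension come from isoparametric submanifolds. Following Heintze, Liu and Olmos \cite{HLO}, we call $M$ {\it isoparametric} if its normal bundle is flat, each normal space is the tangent space of a totally geodesic submanifold (a {\it section}), and the locally defined nearby parallel submanifolds have constant mean curvature in the radial direction. In space forms this is Terng's notion \cite{T1}. Principal orbits of polar actions are examples.

Liu and Terng \cite{LT1,LT2} showed that isoparametric submanifolds of Euclidean spaces and spheres have ancient MCF. Liu and Radeschi \cite{LR} treated symmetric spaces of non-negative curvature. In real hyperbolic spaces, the case of hypersurfaces is due to Reis and Tenenblat \cite{RT} and the general case to Liu and Yang \cite{LY}. The basis of \cite{LY} is Wu's theorem \cite{W}, which builds every isoparametric submanifold of a real hyperbolic space from one in a sphere.

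In the other hyperbolic spaces, isoparametric submanifolds of codimension greater than one have been classified only in $\C H^2$ \cite{DDV}. For $\C H^m$, D\'iaz-Ramos, Dom\'inguez-V\'azquez and Sanmart\'in-L\'opez classified the hypersurfaces \cite{DDS}, and polar actions were classified in \cite{DDK}. For $\HH H^m$ there are classifications of cohomogeneity one actions \cite{DDR} and of polar actions without singular orbits \cite{DL}. Inhomogeneous hypersurfaces were constructed in \cite{DD}. The main difficulty is that the principal curvatures need not be constant. They become constant after lifting by the Hopf fibration, but the lifted metric is indefinite, so they may be non-real and have Jordan blocks.

Our aim is to extend the theorems of Wu and of Liu and Yang to $\F H^m$ in every codimension, where $\F=\C$ or $\HH$. Let $\F_1$ be the group of unit scalars, and let $V=\F^{m,1}$ be the right vector space $\F^{m+1}$ with
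\[ (x,y)=-\bar x_0y_0+\sum_{i=1}^m\bar x_iy_i,\qquad \ip xy=\re\,(x,y). \]
Then $\F H^m=\Q/\F_1$, where $\Q=\{x\mid\ip xx=-1\}$. We write $\wt M\subset\Q$ for the preimage of $M\subset\F H^m$. A real subspace of $V$ is {\it totally real} if $(\cdot,\cdot)$ is real on it. Fix null vectors $p,q$ with $(p,q)=-1$ and identify $(p\F+q\F)^\perp$ with $\F^{m-1}$. Every $x\in\Q$ has a unique expression
\begin{equation}\label{coord}
x=(q+v+pz)\lambda,\qquad v\in\F^{m-1},\quad z,\lambda\in\F .
\end{equation}
Both $v$ and $h=1/|\lambda|$ are functions on $\F H^m$, and the level sets of $h$ are the horospheres centered at the ideal point $p\F$. For a real subspace $\fw\subset\F^{m-1}$, let $v^\perp$ be the component of $v$ in $\fw^\perp$, and put $W_\fw=\{v^\perp=0\}$. These are the minimal submanifolds used in \cite{DD}.

\begin{thm}\label{main}
Let $M$ be a connected submanifold of $\F H^m$, $m\ge2$, of positive dimension and codimension. Then $M$ is isoparametric if and only if it is congruent to an open part of one of the following.
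\begin{itemize}
\item[(I)] The submanifold with lift $r\wt M_1\times M_2\subset\F^{l,1}\times\F^{m-l}$, where $0\le l\le m$ and $r\ge1$. Here $M_2$ is a full, compact, $\F_1$-invariant isoparametric submanifold of the Euclidean space $\F^{m-l}$, lying in the sphere of radius $\sqrt{r^2-1}$ about $0$, and $M_1\subset\F H^l$ is one of the following:
\begin{itemize}
\item[(a)] $\F H^l$ itself, with $l<m$;
\item[(b)] a complete isoparametric hypersurface of the real hyperbolic space $\F H^1$;
\item[(c)] a tube around $\R H^l\subset\C H^l$ or around $\C H^l\subset\HH H^l$, with $l\ge2$;
\item[(d)] an orbit of maximal dimension of $SO_0(l,1)\times Sp(1)$ in $\HH H^l$, with $l\ge2$, where $Sp(1)$ multiplies the coordinates from the left.
\end{itemize}
\item[(II)] The submanifold $\{v^\perp/h\in M_2\}$.
\item[(III)] The submanifold $\{v^\perp\in M_2,\ h=1\}$.
\end{itemize}
In (II) and (III), $\fw$ is any real subspace of $\F^{m-1}$, and $M_2$ is a compact isoparametric submanifold of $\fw^\perp$, possibly a point, which lies in a sphere about $0$ and whose normal spaces in $\fw^\perp$ are totally real.
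\end{thm}

Here {\it full} means not contained in an affine hyperplane. The orbits in (d) have codimension $\min(l,3)$. The factors $M_2$ in (I) are the lifts of isoparametric submanifolds of $\F P^{m-l-1}$, whose classification was completed in \cite{DK}. In particular, the theorem describes the principal orbits of all polar actions on $\HH H^m$.

\begin{thm}\label{flow}
Let $M$ be one of the complete submanifolds in Theorem \ref{main}. Then $M$ has a MCF $f(\cdot,t)$ by parallel submanifolds, with maximal interval of existence $(-\infty,T)$.
\begin{itemize}
\item[(1)] If $M$ has type (I), or if $M_2$ is not a point, then $T<\infty$ and $f(\cdot,t)$ collapses to a focal submanifold as $t\to T$.
\item[(2)] If $M$ has type (II) and $M_2$ is a point, then $T=\infty$ and $f(\cdot,t)$ converges to $W_\fw$, which is minimal but not totally geodesic.
\item[(3)] If $M$ has type (III) and $M_2$ is a point, then $T=\infty$ and $f(\cdot,t)$ converges to the ideal point $p\F$.
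\item[(4)] $M$ is minimal only if $M=W_\fw$ with $\fw^\perp$ totally real. In all other cases $f(\cdot,t)$ converges, as $t\to-\infty$, to an immersion of $M$ in the ideal boundary.
\end{itemize}
\end{thm}

As in \cite{DDS}, we work with the lift $\wt M$. For this reason the Cayley hyperbolic plane, which has no Hopf fibration, is not covered. The first ingredient of the proof is a Cartan formula valid in every codimension and for every eigenvalue. Hahn \cite{Ha} proved such a formula for hypersurfaces, at real eigenvalues without Jordan blocks. We obtain it from a stationary phase expansion, by a mechanism which resembles the locus conditions in the theory of Huygens' principle \cite{CFV}. The same expansion shows that sections are totally real. The second ingredient is the rigidity of lifts with nilpotent shape operators, for which we use a Gauss parametrization in the spirit of Dajczer and Gromoll \cite{DG}.

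Section \ref{pre} fixes notation and verifies the examples. Section \ref{roots} contains the Cartan formula and its consequences, and Section \ref{nil} treats nilpotent shape operators. The two theorems are proved in Sections \ref{pf1} and \ref{pf2}.

\section{Preliminary}\label{pre}

\subsection{The Hopf fibration.}

Put $d=\dim_\R\F$ and $x^\pF=\{y\mid(x,y)=0\}$. The symbol $\perp$ and the word orthogonal refer to $\ip\cdot\cdot$. For $a\in\F$, the number $\ip{xa}y$ is the Euclidean product of $a$ and $(x,y)$. We often use two elementary facts.
\begin{itemize}
\item If $x$ is timelike, then $x^\pF$ is positive definite, and a totally null real subspace of $x^\perp$ has dimension at most $d-1$.
\item If $p\neq0$ is null, then $p^\pF$ is positive semidefinite and its null vectors form $p\F$.
\end{itemize}

The projection $\pi:\Q\to\F H^m$ is a semi-Riemannian submersion with totally geodesic fibers. The vertical space at $x$ is $x\im\F$, and the horizontal space is $x^\pF$. The Jacobi operator of a unit tangent vector $\xi$ of $\F H^m$ has the eigenspaces $\xi\im\F$ and $\xi^\pF$, with curvatures $-4$ and $-1$. For $\eta\in\xi^\pF$ and $a\in\im\F$ we have $R(\xi,\xi a)\eta=\pm2\eta a$.

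Let $N$ be a submanifold of $\F H^m$. The lift $\wt N$ has index $d-1$, and its normal space $\nu$ in $\Q$ is horizontal. Lifted normal fields satisfy $\eta(x\lambda)=\eta(x)\lambda$. So the shape operators of $\wt N$ satisfy
\begin{equation}\label{vert}
A_\eta(xa)=-(\eta a)^\top\quad(a\in\im\F),\qquad (x,A_\eta y)=-(\eta,y),
\end{equation}
where the second formula is adjoint to the first. With respect to the horizontal and vertical spaces,
\begin{equation}\label{block}
A_\eta=\begin{pmatrix}A^N_\eta&-B_\eta\\ B_\eta^T&0\end{pmatrix},\qquad B_\eta a=(\eta a)^\top,\qquad \tr A_\eta^2=|A^N_\eta|^2-2|B_\eta|^2 ,
\end{equation}
where $A^N$ is the shape operator of $N$. In particular $N$ and $\wt N$ have the same mean curvature. At a point \eqref{coord} of $\wt W_\fw$ with $\lambda>0$, the normal space is $\{u+p(v,u)\mid u\in\fw^\perp\}$.

\subsection{Isoparametric submanifolds and their lifts.}

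Let $M$ be isoparametric, of dimension $n>0$ and codimension $k>0$. A parallel orthonormal normal frame $\xi_1,\dots,\xi_k$ and the normal exponential map identify a neighborhood of a point of $M$ with an open subset of $M\times\Sigma$, where $\Sigma$ is a section. Sections are totally geodesic, so the Jacobi fields tangent to the parallel submanifolds stay normal to them, and the metric on the second factor does not depend on the first. By the mean curvature condition, the volume element is the product volume element times a function on $\Sigma$ (cf. \cite{HLO}). Hence the mean curvature vector $H$ of $M$ is parallel. The system $\Delta^\perp H=0$ is elliptic, so $M$ is real analytic \cite{Mo}. It therefore suffices to identify an open piece of $M$, and we shrink $M$ freely.

Let $\fa=\R^{k,1}$, with coordinates $X_0,\dots,X_k$ and timelike unit vector $e=(1,0,\dots,0)$. Each $X\in\fa$ defines a normal field of $\wt M$ in $V$, namely
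\[ \hat X(x)=X_0x+\sum_{i\ge1}X_i\xi_i(x). \]
The tangential part of $d\hat X$ is $L_X=X_0-\sum X_iA_{\xi_i}$, and \eqref{vert} becomes
\begin{equation}\label{vertL}
L_X(xa)=(\hat Xa)^\top,\qquad (x,L_Xy)=(\hat X,y).
\end{equation}
Near $X=e$ the map $(x,X)\mapsto\hat X(x)$ gives coordinates on $V$. Its Jacobian is the homogeneous polynomial $\vartheta(X)=\det L_X$. By the above description of the volume element, $\vartheta$ does not depend on $x$.

Now let $M$ be any submanifold with totally real normal spaces. These are tangent to totally geodesic real hyperbolic spaces. The vertical derivatives $\xi a$ of a lifted normal field $\xi$ are tangent to $\wt M$, so parallel normal fields of $M$ and of $\wt M$ correspond. This gives the following criterion.

\begin{lem}\label{crit}
A submanifold $M$ with totally real normal spaces is isoparametric if and only if $\wt M$ has flat normal bundle in $V$ and $\det L_X$ is constant for every parallel normal field $\hat X$. In this case $d\hat X=L_X$.
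\end{lem}

\begin{lem}\label{examples}
The submanifolds listed in Theorem \ref{main} are isoparametric.
\end{lem}
\begin{proof}
In (I), the hypersurfaces (b) and (c) are homogeneous. The lift of (d) is an orbit of $SO_0(l,1)\times SO(4)$ in $\R^{l,1}\otimes\R^4$. The diagonal matrices form a totally real subspace orthogonal to these orbits, so the action is polar. The curvature normals of $M_2$ span its normal spaces, and they are equivariant because $\F_1$ is connected. So all parallel normal fields $\xi$ of $M_2$ are equivariant. Thus $\xi a$ is tangent for $a\in\im\F$, and the normal spaces are totally real. Lemma \ref{crit} now applies to the product.

In (II) and (III), let $u$ be a parallel normal field of $M_2$, evaluated at $v^\perp/h$. Where $\lambda>0$, the normal space of $\wt M$ in $V$ is spanned by $x$ and the fields $Y_u=u+p\im(v,u)$, together with $p$ in type (III). Extend these fields equivariantly. They span totally real spaces and their derivatives are tangent. The differentials of $Y_u$ and $p$ preserve the flag
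\[ p\im\F\subset T\wt M\cap p^\pF\subset T\wt M \]
and vanish on its first and last graded pieces. The middle piece is $\fw\oplus TM_2$, and there they induce $0\oplus du$ and $0$. So all eigenvalues are constant.
\end{proof}

\section{Roots of isoparametric submanifolds}\label{roots}

Throughout this section $M$ is isoparametric and $m\ge2$.

\subsection{A residue formula.}

Write $\hat X=X_0x+\eta$. Since $\nu$ is curvature invariant, it is the sum of its intersections with $\eta\F$ and $\eta^\pF$. The metric of the cone over the section is
\[ Y\longmapsto\ip YY-|\im(\hat X,\hat Y)|^2/\ip XX . \]
Its inverse $g^{ij}=\ip{dX_i}{dX_j}$ is therefore the flat inverse metric of $\fa$, minus $|\eta|^2/X_0^2$ times the projection onto $\nu\cap\eta\im\F$. On functions of $X$ alone, the Laplacian of $V$ is $\Box=\vartheta^{-1}\partial_i\vartheta g^{ij}\partial_j$. Put
\[ U=\vartheta^{-1/2}\partial_i\big(g^{ij}\partial_j\vartheta^{1/2}\big)=-\vartheta^{1/2}\,\Box\,\vartheta^{-1/2}. \]

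\begin{prop}\label{res}
As a rational function of $X_0\in\C$, the function $U$ has no residues.
\end{prop}
\begin{proof}
Let $\chi$ be a cutoff function on $\wt M$ with small support, equal to $1$ near a point $x_0$. For $Z\in V$ near $x_0$ put
\[ I(Z)=\int_{\wt M}e^{\sqrt{-1}\sigma\ip Zy}\chi(y)\,dy . \]
Since $\ip yy=-1$, we have $\Box I=\sigma^2I$. For $Z=\hat X(x)$ the only critical point of the phase is $y=x$. The critical value is $-X_0$ and the Hessian is $-\ip{L_X\cdot}\cdot$. The stationary phase formula \cite[Theorem 7.7.5]{Ho} gives an expansion as $\sigma\to\infty$, which may be differentiated in $Z$:
\[ I\sim C\sigma^{-\dim\wt M/2}e^{-\sqrt{-1}\sigma X_0}\vartheta^{-1/2}\Big(1+\frac{c_1(x,X)}{\sqrt{-1}\sigma}+\cdots\Big). \]
The coefficient $c_1$ is a polynomial in the inverse Hessian and the higher derivatives of the phase at $x$. The phase is linear in $X$, so $c_1$ is rational in $X$. We have $\nabla X_0=-x=-\partial_0$ and $\Box X_0=-\partial_0\log\vartheta$. Substituting the expansion in $\Box I=\sigma^2I$ gives $2\partial_0c_1=U$.
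\end{proof}

\begin{prop}\label{real}
The normal spaces of $M$ are totally real.
\end{prop}
\begin{proof}
Suppose not, so that $k\geq2$. Let $\xi$ be a parallel unit normal field and put $\mathbb B=\{a\in\F\mid\xi a\in\nu\}$. The sections are mutually isometric symmetric spaces of rank one. So $b=\dim\mathbb B$ is independent of $\xi$ and of the point, and $b\ge2$. Choose a local lift $M\to\wt M$ along which $i\in\mathbb B$. Then $\nu=\xi\mathbb B\oplus\nu'$ with $\nu'\subset\xi^\pF$, and $\nu'i=\nu'$ by curvature invariance.

We claim that $L=1-A_\xi$ is singular. Along the lift, the null vector $\zeta=x+\xi$ satisfies $d\zeta(y)\in Ly+\zeta\F$, where $y\in TM$ is regarded as a horizontal vector. By \eqref{vertL}, $(\zeta,Ly)=(\xi,y)+(\xi,Ly)$, which is orthogonal to $\mathbb B$. So $\ip{d\zeta}{\zeta a}=0$ for $a\in\mathbb B$. Take the exterior derivative of this equation for $a=i$. It shows that $d\zeta(TM)$ is isotropic for the symplectic form $\ip{y}{y'i}$ of $V$. If $\Lambda\subset\nu'$ is Lagrangian, then $d\zeta(TM)+\zeta\mathbb Bi+\Lambda$ is isotropic too.

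Assume that $L$ is invertible. The tangential part of $Ly+\zeta a$ is $L(y+x\im a)$, so the isotropic space has dimension $n+b+(k-b)/2$. This is at most $\frac12\dim V=(n+k+d)/2$, whence $n\le d-b$. Since $\xi\mathbb B^\perp$ is tangent to $M$, it is all of $TM$. Then $\nu'$ contains an $\F$-line, and curvature invariance gives $b=d$ and $n=0$. This contradiction proves the claim.

Thus $\vartheta$ vanishes on the null cone. Write $\vartheta=(-\ip XX)^s\vartheta_1$, with $s\ge1$ and $\vartheta_1$ not divisible by $\ip XX$. Since $g^{ij}\partial_j\ip XX=2X_i$, Euler's identity gives
\[ U=\vartheta_1^{-1/2}\partial_i\big(g^{ij}\partial_j\vartheta_1^{1/2}\big)+\frac{s(s+k-1+\deg\vartheta_1)}{\ip XX}. \]
For generic $\eta$ this has a nonzero residue at $X_0=|\eta|$, which contradicts Proposition \ref{res}.
\end{proof}

\subsection{The Cartan formula.}

By Lemma \ref{crit} and the Ricci equation, the operators $L_X$ commute. So $T\wt M\otimes\C$ is the orthogonal sum of their joint generalized eigenspaces $G_\alpha$. Here $\alpha\in\fa\otimes\C$, the operator $L_X$ has the eigenvalue $\ip\alpha X$ on $G_\alpha$, and
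\[ \vartheta(X)=\prod_\alpha\ip\alpha X^{m_\alpha},\qquad m_\alpha=\dim G_\alpha . \]
All products are extended bilinearly in $\sqrt{-1}$, which is independent of the units of $\F$. We call the $\alpha$ the {\it roots} of $M$. No two are proportional, since $\ip\alpha e=1$. We rescale them when convenient.

\begin{lem}\label{cartan}
For every root $\alpha$ and every complex plane $\Pi\ni\alpha$,
\begin{equation}\label{C}
\sum_{\beta\in\Pi,\ \beta\ne\alpha}m_\beta\frac{\ip\alpha\beta}{\det_\Pi(\alpha,\beta)}=0 .
\end{equation}
A null root is orthogonal to all roots. For non-null roots, the number $\ip\alpha\beta^2/(\ip\alpha\alpha\ip\beta\beta)$ is real and non-negative.
\end{lem}
\begin{proof}
Now $g^{ij}$ is flat, and
\[ 4U=\sum_\alpha\frac{m_\alpha(m_\alpha-2)\ip\alpha\alpha}{\ip\alpha X^2}+\sum_{\alpha\ne\beta}\frac{m_\alpha m_\beta\ip\alpha\beta}{\ip\alpha X\ip\beta X}. \]
By Proposition \ref{res}, $\sum_{\beta\ne\alpha}m_\beta\ip\alpha\beta/\ip\beta X$ vanishes on $\alpha^\perp$. Reciprocals of pairwise non-proportional linear forms are linearly independent, so \eqref{C} follows.

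Suppose that $\Pi$ contains at least two roots. First let $\Pi$ be nondegenerate, and use coordinates in a null basis. If $\alpha$ is null, all quotients in \eqref{C} are equal and nonzero, which is impossible. So the roots in $\Pi$ are proportional to vectors $(e^{\rho_\beta},e^{-\rho_\beta})$, and \eqref{C} reads $\sum m_\beta\coth(\rho_\alpha-\rho_\beta)=0$. Since $\re\coth\rho$ has the sign of $\re\rho$, all $\rho_\beta$ have the same real part. The number in the lemma is $\cosh^2(\rho_\alpha-\rho_\beta)\ge0$.

Next suppose that the metric on $\Pi$ has rank one. The non-null roots are proportional to vectors $(1,t_\beta)$, and $\sum_{\beta\neq\alpha} m_\beta/(t_\alpha-t_\beta)=0$. Multiplying by $m_\alpha t_\alpha$ and summing over $\alpha$ shows that there is at most one of them. So distinct roots in a degenerate plane are orthogonal.
\end{proof}

Let $y$ be a joint eigenvector for $\alpha$, where $\ip\alpha e=1$, and put $b=(x,y)\in\im\F\otimes\C$. By \eqref{vertL}, $(\hat X,y)=\ip\alpha Xb$. Hence
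\begin{equation}\label{eig}
y=\hat\alpha b+y',\qquad \ip y{\bar y}=\ip\alpha{\bar\alpha}|b|^2+|y'|^2,
\end{equation}
where $(\hat X,y')=0$ for all $X$, and the bar is conjugation in $\sqrt{-1}$. If $\alpha$ is real and spacelike, all joint eigenvectors are spacelike. Their orthogonal complement in $G_\alpha$ is invariant and contains no joint eigenvector, so it is zero. Thus for a {\it spacelike root}, $G_\alpha$ is positive definite and the $L_X$ act on it as scalars. Since $\wt M$ is indefinite, not all roots are spacelike.

\begin{lem}\label{alt}
One of the following holds.
\begin{itemize}
\item[(1)] There is a real null root, and all other roots are spacelike and orthogonal to it.
\item[(2)] There is a unit timelike vector $o\in\fa$ orthogonal to all spacelike roots, such that every other root is proportional to $o+\sqrt{-1}w_\alpha$ with $w_\alpha\in o^\perp$ and $|w_\alpha|\le1$.
\end{itemize}
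\end{lem}
\begin{proof}
Let $\alpha$ be non-real. Then $G_\alpha\perp G_{\bar\alpha}$, so \eqref{eig} gives $b\ne0$ and $\ip\alpha{\bar\alpha}\le0$. The root $\alpha$ is not null, for otherwise its real and imaginary parts would span a totally null plane, by Lemma \ref{cartan}. Rescale it so that $\ip\alpha\alpha<0$. After a further real rescaling, $\alpha=o_\alpha+\sqrt{-1}w_\alpha$, where $o_\alpha$ is a future unit timelike vector, $w_\alpha\perp o_\alpha$ and $|w_\alpha|\le1$. Real timelike roots have this form with $w_\alpha=0$. We call all roots of this form {\it timelike}.

A real null root cannot be orthogonal to a timelike root or to another null root. So if there is a null root, (1) holds.

Suppose there is none. Apply the last statement of Lemma \ref{cartan} to $\alpha,\beta$ and to $\alpha,\bar\beta$. It shows that each $o_\alpha$ is orthogonal to all $w_\beta$ and to all spacelike roots. Suppose the $o_\beta$ are not all equal. Take $\alpha$ such that $o_\alpha$ spans an extreme ray of the cone they generate. Choose $X$ in their span with $\ip X{o_\alpha}=0$ and $\ip X{o_\beta}>0$ whenever $o_\beta\neq o_\alpha$. Summing \eqref{C} over the planes through $\alpha$ not orthogonal to $X$, we get
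\[ \sum_{o_\beta\ne o_\alpha}m_\beta\frac{\ip{o_\alpha}{o_\beta}-\ip{w_\alpha}{w_\beta}}{\ip{o_\beta}X}=0 . \]
The terms with $w_\beta$ cancel in conjugate pairs, and the others are negative. This is a contradiction.
\end{proof}

The next lemma is the classical reflection argument (cf. \cite{T1}), carried out over $\C$.

\begin{lem}\label{refl}
Let $\alpha$ be a non-null root such that all $L_X$ act on $G_\alpha$ as scalars over an open set. Then the reflection $s_\alpha$ in $\alpha^\perp$ permutes the root lines and preserves their multiplicities.
\end{lem}
\begin{proof}
Complexify $\wt M$. For generic $X\in\alpha^\perp$, the map $\hat X$ has constant rank and its fibers are tangent to $G_\alpha$. Its image $F$ has tangent space $\bigoplus_{\beta\ne\alpha}G_\beta$. The shape operator of $F$ in the direction $\hat Z$ is $-L_ZL_X^{-1}$. Its determinant is a constant multiple of $P(Z)=\prod_{\beta\ne\alpha}\ip\beta Z^{m_\beta}$.

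Along a fiber, $\hat Y$ is constant for $Y\in\alpha^\perp$. The vector $\hat\alpha$ fills an open subset of a complex sphere about $0$ in the fixed space $\C\hat\alpha\oplus G_\alpha$. So the determinant in the direction $\hat Y+t\omega$ is the same for all $\omega$ in this open set. The sphere is connected, so it is also the same for $\omega=-\hat\alpha$. Thus $P(Y+t\alpha)=P(Y-t\alpha)$.
\end{proof}

\section{Submanifolds with nilpotent shape operators}\label{nil}

\begin{prop}\label{nilp}
Let $N$ be a connected analytic submanifold of $\F H^m$ such that all shape operators of $\wt N$ are nilpotent. If they all vanish, then $\nu$ is a constant $\F$-subspace of $V$. Otherwise $N$ is congruent to an open part of some $W_\fw$.
\end{prop}

The first statement follows from \eqref{vert}, and we turn to the second. Write $A=A_\eta$. By the canonical form of self-adjoint operators \cite[Theorem 5.1.1]{GLR}, $T_x\wt N$ is an orthogonal sum of blocks. Each block has a basis $e_{-j},e_{-j+1},\dots,e_j$, where $2j\in\mathbb Z$, and a sign $\epsilon$, such that
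\[ Ae_i=e_{i+1},\qquad Ae_j=0,\qquad \ip{e_i}{e_{i'}}=\epsilon\,\delta_{i,-i'}. \]

\begin{lem}\label{form}
Every $j$ is an integer, $\epsilon=1$ if $j>0$, and $\sum j\le d-1$. If $A^3=0$, then $\im A=A(x\im\F)+\im A^2$.
\end{lem}
\begin{proof}
The $e_i$ with $i>0$ and the $e_0$ with $\epsilon=1$ span a maximal positive semidefinite subspace, and the vertical space is a complement to it. So the remaining coordinates $y_i$ of a vertical vector $y$ can be prescribed freely. By \eqref{vert}, the form $\ip{Ay}y=\sum\epsilon\sum_{i+i'=-1}y_iy_{i'}$ vanishes on the vertical space. In a block with $j\notin\mathbb Z$, prescribe $y_{-1/2}=1$. In a block with integral $j>0$ and $\epsilon=-1$, prescribe $y_{-1}=y_0=1$. With all other free coordinates zero, either choice gives $\ip{Ay}y\ne0$. So there are no such blocks. The other statements follow from the complementarity.
\end{proof}

Since $d\le4$, the list of positive $j$ is $(1,\dots,1)$, $(2)$, $(3)$ or $(2,1)$. Choose a small open subset $\mathcal U$ of the normal bundle of $\wt N$ on which $A\ne0$ and this {\it type} is constant. The Gauss map $(x,\eta)\mapsto\eta$ has constant rank on $\mathcal U$. Its image $\Gamma\subset V$ has tangent and normal spaces
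\[ E=\nu\oplus\im A\supset\eta\F,\qquad K=E^\perp=\R x\oplus\ker A . \]
The fiber over $\eta$ is open in $K\cap\Q$, and $\mathcal U$ is open in the bundle of these quadrics over $\Gamma$. The radical $E_0=E\cap K$ is spanned by the top vectors $e_j$ of the blocks with $j>0$. Put $\bar E=E/E_0$ and $\bar K=K/E_0$. The space $\bar E$ is positive definite in type $(1,\dots,1)$ and Lorentzian in type $(2,1)$.

Let $D$ be the flat connection of $V$. For $\kappa\in K$, let $S_\kappa(\varepsilon,\varepsilon')=\ip{D_\varepsilon\varepsilon'}\kappa$ be the second fundamental form of $\Gamma$. Differentiating $\ip x\varepsilon=0$ and the tangent field $\eta a$, we get
\begin{equation}\label{S}
S_x(Ay,\varepsilon)=\ip y\varepsilon,\qquad S_\kappa(\eta a,\varepsilon)=\ip{\varepsilon a}\kappa\quad(a\in\F).
\end{equation}
The first formula gives $S_x(E_0,E_0)=0$. The fiber spans $K$, so $S_\kappa(E_0,E_0)=0$ for all $\kappa$. For $\zeta\in E_0$ we can therefore define $y_\kappa(\zeta)\in\bar E$ by
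\[ \ip{y_\kappa(\zeta)}\varepsilon=S_\kappa(\zeta,\varepsilon). \]
It is bilinear in $(\kappa,\zeta)$. For $x$ in the fiber, $y_x(e_j)=e_{j-1}$. In particular
\begin{equation}\label{pos}
\ip{y_x(\zeta)}{y_x(\zeta)}\ge0 .
\end{equation}
In type $(2,1)$ we denote the top vectors of the two blocks by $\zeta,\zeta'$, and put $\ell=y_x(\zeta)$ and $\ell'=y_x(\zeta')$. Then $\ell$ is null, and $\ell'$ is a unit vector orthogonal to $\ell$.

\begin{lem}\label{tors}
We have $y_{\zeta'}(\zeta)=0$ for all $\zeta,\zeta'\in E_0$. The distribution $E_0$ is integrable, its leaves are open in the affine spaces $\eta+E_0$, and $E_0$ lies in a null $\F$-line.
\end{lem}
\begin{proof}
For sections $\zeta,\zeta'$ of $E_0$, the vector $D_\zeta\zeta'$ lies in $E$. Let $\tau$ be its class in $\bar E$. Then
\[ \ip\tau\varepsilon=-S_{\zeta'}(\zeta,\varepsilon)=-\ip{D_\varepsilon\zeta}{\zeta'}=\ip{D_\varepsilon\zeta'}\zeta . \]
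So $\tau=-y_{\zeta'}(\zeta)$, and $\tau$ is skew in $\zeta,\zeta'$. In particular $D_{\zeta'}\zeta'\in E_0$, and $[\zeta,\zeta']$ has class $2\tau$. Since $D$ is flat,
\[ 0=\ip{D_\zeta D_{\zeta'}\zeta'-D_{\zeta'}D_\zeta\zeta'-D_{[\zeta,\zeta']}\zeta'}{\zeta}=0-\ip\tau\tau-2\ip\tau\tau . \]
Thus $\tau=0$ if $\bar E$ is definite. It also vanishes if $\dim E_0=1$.

In type $(2,1)$, apply \eqref{pos} at the points $x+s\zeta'$ of the fiber, where $y_{x+s\zeta'}(\zeta)=\ell-s\tau$. We find that the null vectors $\ell$ and $\tau$ are orthogonal. So $\tau=c\ell$ for some $c\in\R$, that is, $y_{\zeta'+cx}(\zeta)=0$. By \eqref{S} this gives $(\zeta,\zeta'+cx)=0$. Hence $\zeta'+cx$ is not timelike, and $c=0$.

So $D_\zeta\zeta'\in E_0$ in all cases, which proves the statement about the leaves. Finally, $y_{\zeta'}(\zeta)=0$ and \eqref{S} give $(\zeta,\zeta')=0$.
\end{proof}

\begin{lem}\label{cube}
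We have $A^3=0$ on $\mathcal U$.
\end{lem}
\begin{proof}
For $\mu\in E_0$, Lemma \ref{tors} allows us to regard $S_\mu$ as a self-adjoint operator on $\bar E$. Let $\mu$ be small, and extend it to a small section of $E_0$. The tangent space of $\Gamma$ at $\eta+\mu$ consists of the vectors $\varepsilon+D_\varepsilon\mu$. So in $E_0^\perp/E_0=\bar K\oplus\bar E$, the normal space $\bar K_\mu$ at $\eta+\mu$ consists of the vectors
\[ \kappa(\mu)=\kappa-\psi_\kappa(\mu),\qquad \psi_\kappa(\mu)=(1-S_\mu)^{-1}y_\kappa(\mu). \]
At that point, $y_{\kappa(\mu)}(\zeta)$ is the component of $\partial_\zeta\psi_\kappa$ orthogonal to $\bar K_\mu$.

Suppose $A^3\ne0$. Let $\zeta$ be the top vector of the largest block, and put $S=S_\zeta$ and $\ell=y_x(\zeta)$. At $\mu=t\zeta$ we have
\begin{equation}\label{psi}
\partial_\zeta\psi_\kappa=(1-tS)^{-2}y_\kappa(\zeta),\qquad \ip{\partial_\zeta\psi_\kappa}{\kappa'(\mu)}=-t\ip{(1-tS)^{-3}y_\kappa(\zeta)}{y_{\kappa'}(\zeta)}.
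\end{equation}
We claim that the vectors $S^i\ell$, $i\ge0$, span a totally null subspace.

{\it Types $(2)$ and $(3)$.} Here $y_\kappa(\zeta)$ is null for $\kappa$ in the fiber, hence for all $\kappa\in K$, at every point of $\Gamma$. Assume that $\ip{S^iy_\kappa(\zeta)}{y_{\kappa'}(\zeta)}=0$ for all $\kappa,\kappa'$ and all $i<j$. By \eqref{psi}, the component of $\partial_\zeta\psi_\kappa$ in $\bar K_\mu$ is $O(t^{j+1})$. Since the other component is null,
\[ \binom{j+3}3t^j\ip{S^jy_\kappa(\zeta)}{y_\kappa(\zeta)}+O(t^{j+1})=0 . \]
The claim follows by polarization and induction on $j$.

{\it Type $(2,1)$.} For small $\mu\in E_0$, the point $x+\mu$ lies in the fiber and $y_{x+\mu}=y_x$. So at this point too, $\ell$ is proportional to the class of the vector $e_1$ of the larger block, and \eqref{S} gives $S_{x+\mu}(\ell,\ell)=0$. Hence $\ip{S_\mu\ell}\ell=0$ for all $\mu\in E_0$. By \eqref{pos}, the function $\kappa\mapsto\ip{y_\kappa(\zeta)}{y_\kappa(\zeta)}$ has a local minimum at $x$. So $\ell\perp y_\kappa(\zeta)$ for all $\kappa$. At $\mu=t\zeta$,
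\[ \partial_\zeta\psi_x=\ell+2tS\ell+3t^2S^2\ell+O(t^3),\qquad \partial_{\zeta'}\psi_x=\ell'+t(S\ell'+S_{\zeta'}\ell)+O(t^2), \]
and the components of these vectors in $\bar K_\mu$ are $O(t^2)$ and $O(t)$. So the Gram determinant of $y_{x(\mu)}(\zeta)$ and $y_{x(\mu)}(\zeta')$ is
\[ t^2\big(10\ip{S\ell}{S\ell}-9\ip{S\ell}{\ell'}^2\big)+O(t^3). \]
It vanishes, because the type is constant. Both $S\ell$ and $\ell'$ lie in the positive semidefinite space $\ell^\perp$. The Cauchy--Schwarz inequality forces $S\ell$ to be null. So $S\ell\in\R\ell$, and the claim holds.

Let $\mathcal Y\subset E$ be the preimage of the span of the $S^i\ell$, and put $\mathbb B=\{a\in\F\mid\eta a\perp\mathcal Y\}$. For $a\in\mathbb B$ and $y\in\mathcal Y$, \eqref{S} gives
\[ \ip{\zeta\bar a}x=-\ip{\zeta a}x=-\ip\ell{\eta a}=0,\qquad \ip{\zeta\bar a}y=\ip{Sy}{\eta a}=0 . \]
So $\mathcal Y+\{\zeta\bar a\mid a\in\mathbb B\}$ is totally null and orthogonal to $x$. The map $(\eta,\cdot)$ annihilates $\zeta\F$ and sends $\mathcal Y$ onto $\mathbb B^\perp$. Hence this null space has dimension at least $d$, which is impossible.
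\end{proof}

\begin{proof}[Proof of Proposition \ref{nilp}]
We now know that $E_0=\im A^2$ lies in a null line $p\F$. By Lemma \ref{form}, $E=\nu+\eta\F+E_0$. We first show that $p\F$ is constant on $\Gamma$. It is constant along $\eta\F$ by equivariance, and along $E_0$ by Lemma \ref{tors}.

Let $\eta'\in\nu$, and let $\zeta$ be a nowhere zero section of $E_0$. Put $\zeta(s)=\zeta(\eta+s\eta')\in T_x\wt N$ and $\dot\zeta=D_{\eta'}\zeta$. Differentiating $A_{\eta+s\eta'}\zeta(s)=0$ gives $A_{\eta'}\zeta=-A\dot\zeta$. By Lemma \ref{tors}, $\dot\zeta\perp E_0$. So $A^2\dot\zeta=0$ and $A\dot\zeta\in E_0$. Thus the nilpotent operator $A_{\eta'}$ preserves $E_0$, and it has a kernel there. The second formula in \eqref{vert} gives first $(\eta',p)=0$, and then $A_{\eta'}E_0=0$.

Hence $E\subset p^\pF$ at every point of $\Gamma$. Since $p\F$ is constant along $\zeta$, for any tangent field $\varepsilon$ we get $D_\varepsilon\zeta=D_\zeta\varepsilon+[\varepsilon,\zeta]\in p^\pF$. Moreover $\zeta(0)\in\ker A_{\eta+s\eta'}$ and $\zeta(s)\in\im A_{\eta+s\eta'}$. So $\zeta(s)-\zeta(0)$ is null, and therefore $\dot\zeta$ is null. It follows that $\dot\zeta\in p\F$, as required.

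Use the coordinates \eqref{coord} for this $p$. Since $p\F\perp\nu$, locally $N=v^{-1}(P)$ for a submanifold $P\subset\F^{m-1}$. Take a curve $x=(q+v(s)+pz)\lambda(s)$ in $\wt N$ with $\lambda>0$ and $z$ fixed. Then $(p,\dot x)$ is real, while $E_0\subset p\im\F$. So $\dot x\perp E_0$ and $A\dot x\in E_0$. Therefore
\[ 0=\ip{A\dot x}{\dot x}=\ip{\ddot x}\eta=\lambda\ip{\ddot v}\eta . \]
The $\F^{m-1}$-components of the vectors $\eta$ span the normal space of $P$. So $P$ is open in an affine subspace. Translations of $v$ are induced by isometries, and the proposition follows by analyticity.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{pf1}

By Lemma \ref{examples}, it remains to show that every isoparametric submanifold $M$ is in the list. We use Terng's results \cite{T1,T2}: a connected isoparametric submanifold of a Euclidean space is an open part of a complete one, and a complete one is the product of an affine subspace and a compact isoparametric submanifold lying in a sphere.

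\medskip
{\bf Step 1}: Suppose there is a null root $\alpha$. Rescale it so that $\hat\alpha=x+\xi$, where $\xi$ is a unit normal. All roots are orthogonal to $\alpha$, so $A_\xi$ has the single eigenvalue $1$. By \eqref{block}, the symmetric matrix $t-A^M_\xi+B_\xi B_\xi^T/t$ is nonsingular for $t>1$, and hence positive definite. At $t=1$ its trace is $n-(n+d-1)+(d-1)=0$. So $A^M_\xi=1+B_\xi B_\xi^T$, and $d\hat\alpha(y)=-\hat\alpha B_\xi^Ty$ for horizontal $y$. Thus $d\hat\alpha$ takes values in $\hat\alpha\im\F$, and $\hat\alpha\in p\F_1$ for a constant null vector $p$.

On the slice $\hat\alpha=p$ we have $\lambda=1$, and $p\im\F$ is tangent to $\wt M$. So locally $M=\{v\in P,\ h=1\}$ for a submanifold $P\subset\F^{m-1}$ of codimension $k-1$. For $X\in\alpha^\perp$ we have $\hat X\in u+p\F$ with $u\in\F^{m-1}$. Since $L_X$ preserves $\im L_\alpha=p\im\F$, these $u$ are normal fields on $P$, and $du$ is induced by $L_X$. So the $u$ are parallel and have constant principal curvatures. They span totally real spaces. By Terng's results, $M$ has type (III).

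\medskip
From now on we are in case (2) of Lemma \ref{alt}. We use the following focal construction twice. Let $\fb\subset\fa$ be a subspace containing $o$, and let $G\subset T\wt M$ be the sum of the eigenspaces of the spacelike roots orthogonal to $\fb$. Let $X\in\fb$ be timelike and orthogonal to no other root. Then $\ker L_X=G$. So the vectors $\hat X(x)$ locally form the cone over the lift of an analytic submanifold $N_\fb$, with normal space $\nu=\fb^\perp\oplus G$. For $Y\in\fb^\perp$, the shape operator is
\begin{equation}\label{focal}
A_{\hat Y}=-L_YL_X^{-1}\ \text{ on }T\wt M\cap G^\perp,\qquad A_{\hat Y}=0\ \text{ on }\fb .
\end{equation}
For generic $Y$ the map $(x,X,Y)\mapsto(\hat X(x),\hat Y(x))$ is a local diffeomorphism to the normal bundle of the cone. So polynomial identities for the operators \eqref{focal} hold for all shape operators of $\wt N_\fb$.

\medskip
{\bf Step 2}: Let $\fb$ be spanned by $o$ and the $w_\alpha$. We reduce to the case $\fb=\fa$. By Lemma \ref{refl}, reflections in spacelike roots preserve $\fb$. So each spacelike root lies in $\fb$ or in $\fb^\perp$. If $\fb\ne\fa$, the operators \eqref{focal} are therefore nilpotent, and Proposition \ref{nilp} applies to $N_\fb$.

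\smallskip
{\bf Case 1}: The shape operators vanish. Then $\nu=\F^{m-l}$ is constant, $G\subset\F^{m-l}$ and $T\wt M\cap G^\perp\subset\F^{l,1}$. So $\wt M$ is locally a product $r\wt M_1\times M_2$. Both factors are isoparametric, with totally real normal spaces $\fb$ and $\fb^\perp$. The factor $M_2$ is $\F_1$-invariant, so its affine hull is an $\F$-subspace. Since its normal spaces are totally real, it is full. If $\fb=\R o$ we obtain (I)(a). Otherwise, if $l=1$, we obtain (I)(b). In the remaining case we replace $M$ by $M_1$, for which $\fb=\fa$.

\smallskip
{\bf Case 2}: $N_\fb$ is open in $W_\fw$, and $A=A_{\hat Y}\ne0$ generically. We first show that all roots are real. The normal vectors of $\wt W_\fw$ lie in $p^\pF$, and hence so does $\im A$. By Lemma \ref{form}, $0\ne\im A^2\subset p\F$. This space is invariant under all $L_X$. So its complexification contains a joint eigenvector $y=A^2y'$, with $y'\in G_\alpha$ for some $\alpha$.

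If $\alpha$ were non-real, $Ay'$ would be orthogonal to its conjugate. It would then lie in $p\F\otimes\C$ and be orthogonal to $\im A$, so that $y=0$. Hence $\alpha$ is real, and we may take $y\in p\F$. As $y$ is null, $\alpha$ is proportional to $o$. By \eqref{vertL}, $(\hat X,p)=0$ for all $X\in o^\perp$. Differentiating gives $\im L_X\subset p^\pF$.

Now suppose $\beta$ is a non-real root, and take $X=w_\beta$. A joint eigenvector $y$ for $\beta$ lies in $\im L_X\otimes\C$ and is orthogonal to $\bar y$. So $y\in p\F\otimes\C$. Then $(\hat X,y)=0$ and $(x,y)\ne0$, which contradicts \eqref{vertL}.

Thus $\fb=\R o$. Write $e=co+Y$ with $Y\perp o$, so that $x=c\hat o+\hat Y$. On the slice $\lambda>0$ we have $\hat Y\in u+p\F$, where $u\in\fw^\perp$ is the value of $v^\perp/h$ at $x$. Along a fiber of $\hat o$, the vector $u$ traces an isoparametric submanifold $M_2$ of $\fw^\perp\cong\nu$. It lies in a sphere about $0$ and has the totally real normal spaces $o^\perp$. In the directions of the slice orthogonal to $G$, the derivative of $\hat Y$ is tangent to $\wt W_\fw$, so $u$ is constant. Hence $M$ has type (II).

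\medskip
{\bf Step 3}: Now the $w_\alpha$ span $o^\perp$. We show that the nonzero ones are $\pm w_1,\dots,\pm w_k$ for an orthonormal basis of $o^\perp$, with a common multiplicity $\mu_0$.

Let $N=N_{\R o}$. By \eqref{focal}, $A_{\hat Y}$ has the eigenvalues $\sqrt{-1}\ip{w_\alpha}Y$. Let $m_0\ge0$ be the multiplicity of the root $o$, and let $2\mu$ be the total multiplicity of the non-real roots. Their generalized eigenspaces span a space of signature $(\mu,\mu)$, so $\mu\le d-1$. We regard the roots as lines in the Euclidean space $\R o\oplus\sqrt{-1}o^\perp$, with metric $-\ip\cdot\cdot$. In terms of polar angles in a plane, \eqref{C} reads $\sum m_\beta\cot(\theta_\beta-\theta_\alpha)=0$. Let $\alpha$ be a timelike root for which $w=w_\alpha$ is longest.

\smallskip
{\bf Case 1}: $k\ge2$, so that $\F=\HH$. Let $w'=w_{\alpha'}$ be linearly independent of $w$. The plane of $\alpha$ and $\alpha'$ contains $\gamma=\sqrt{-1}(w-w')$. Choose polar angles in it such that $\gamma$ is at $\pi/2$ and $\alpha$ is at $\phi\in(0,\pi/2)$. The timelike roots in this plane have angles in $[-\phi,\phi]$ and make acute angles with $\alpha$. By \eqref{C}, $\gamma$ is a root.

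So $\alpha''=s_\gamma\alpha$ is a root of multiplicity $m_\alpha$, and $w''=w_{\alpha''}$ is independent of $w$. Since $\mu\le3$, we get $m_\alpha=1$, and Lemma \ref{refl} applies to $\alpha$. The root $s_\alpha\gamma$ has angle $2\phi-\pi/2$, which must be at least $-\phi$. Hence $\phi\ge\pi/6$, that is,
\[ \cos2\phi=\frac{1+\ip w{w''}}{1+|w|^2}\le\frac12 . \]
Starting from $w'=-w''$, we get the same inequality for $-w''$. Since $|w|\le1$, it follows that $|w|=1$, $w\perp w''$ and $\phi=\pi/6$. Then $s_\alpha\gamma$ is proportional to $\alpha''$, so $m_\gamma=1$. Also $w'=w''$, since otherwise $s_\alpha\alpha'$ would have an angle in $(\pi/6,\pi/2)$.

Applying this to each longest vector proves the assertion, with $\mu_0=1$. Reflections in spacelike roots permute the $\pm w_i$. So the spacelike roots are the $w_i\pm w_j$, of multiplicity $1$, and possibly the $w_i$. By \eqref{C} in the plane of $o$ and $w_i$, the multiplicity of $w_i$ is $m_0$.

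\smallskip
{\bf Case 2}: $k=1$. Let $m_1\ge0$ be the multiplicity of the spacelike root $\gamma$, and let $\tan\phi=|w|$, so that $0<\phi\le\pi/4$. By \eqref{C},
\[ m_1\tan\phi\ge m_0\cot\phi+m_\alpha\cot2\phi, \]
with equality only if $\alpha,\bar\alpha$ are the only non-real roots. So $m_1\ge m_0$, and the assertion holds if $m_1=m_0$. Suppose $m_1>m_0$. Since $m_0+m_1+2\mu=d(m+1)-2$ is even,
\begin{equation}\label{m1}
\dim\nu-1=m_1\ge d(m+1)/2-\mu .
\end{equation}
We exclude three possibilities in turn.

First let $\mu=3$. Then $\nu$ contains $2m$ independent vectors $\eta_s$. Regard the horizontal space as $\C^{2m}$ by right multiplication. For $\lambda=c_1+jc_2$ with $c_1,c_2\in\C$, the determinant of the vectors $\eta_s\lambda$ is a homogeneous polynomial in $(c_1,c_2)$. So it vanishes for some $\lambda\ne0$. This gives $0\ne\eta\in\nu$ with $\eta a\in\nu$, where $a=\lambda i\lambda^{-1}$. By \eqref{vert}, $A_\eta$ annihilates a timelike vector. But the non-real eigenvalues of $A_\eta$ already account for the whole index of $\wt N$, a contradiction.

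Next let $\mu\le2$, and suppose Lemma \ref{refl} applies to $\alpha$. By \eqref{m1}, $m_1>\mu$. So $\gamma$ is the only root of multiplicity $m_1$. This is impossible, as $s_\alpha\gamma$ is not proportional to $\gamma$.

In the remaining case $\F=\HH$, $\mu=m_\alpha=2$ and $m_1\ge4$. At a generic $x\in\wt N$, the eigenvalue $\sqrt{-1}|w|$ of $A_\eta$ has a Jordan block of size two for all $\eta$ in a dense open subset of the unit sphere $S^{m_1}\subset\nu$. The generalized eigenspaces form an analytic bundle of nondegenerate complex planes over this simply connected sphere. So their isotropic lines form two line bundles. The eigenline of a Jordan block is isotropic, so by analyticity it always belongs to the same one of these bundles, say $\mathcal L$. Since $A_{-\eta}=-A_\eta$, we have $\mathcal L_{-\eta}=\overline{\mathcal L_\eta}$.

For $0\ne y\in\mathcal L_\eta$, the real and imaginary parts of $y$ span an oriented totally null plane. The map $(x,\cdot)$ sends it injectively to $\im\HH$. The unit normal of its image defines an odd continuous map $S^{m_1}\to S^2$. This contradicts the Borsuk--Ulam theorem.

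\medskip
{\bf Step 4}: We identify $N$. By Step 3, $\tr A_\eta^2=-2\mu_0$ for unit normals $\eta$. So \eqref{block} gives $|B_\eta|^2=\mu_0+\frac12|A^N_\eta|^2$. Let $P$ be the orthogonal projection of the horizontal space onto $\nu$. Let $P'$ be the average of its conjugates under right multiplication by the standard basis of $\F$. Then
\[ |B_\eta|^2=d-d\ip{P'\eta}\eta,\qquad \tr PP'=\tr P'^2\ge\frac{(\dim\nu)^2}{dm}. \]
So the mean of $|B_\eta|^2$ over the unit sphere of $\nu$ is at most $\dim N/m$. Therefore
\begin{equation}\label{ineq}
\dim N\ge\mu_0m,\quad\text{and $N$ is totally geodesic if equality holds.}
\end{equation}

If $k=1$, then $\dim N=d(m-1)/2+\mu_0$, so $\mu_0\le d/2$. Suppose $\mu_0=d/2$. Then $N$ is totally geodesic of dimension $dm/2$, and $B_\eta\ne0$. A complete totally geodesic submanifold of $\F H^m$ is a standard real, complex or quaternionic hyperbolic subspace, or lies in an $\F H^1$ \cite{CG}. So $N$ is open in $\R H^m\subset\C H^m$ or in $\C H^m\subset\HH H^m$. This is (I)(c).

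It remains to consider $\F=\HH$ and $\mu_0=1$, where $\dim N=m_0+2k-3$. Fix a point of $\wt N$, and let $T$ be its horizontal tangent space. For $\alpha=o+\sqrt{-1}w_1$ we have $\ip\alpha{\bar\alpha}=0$, so $y'=0$ in \eqref{eig}. Thus $\hat w_1a\in T$ for some unit $a\in\im\HH$. Along the fiber of $\hat o$, the vector $\hat w_1$ traces a submanifold of $\nu$ of dimension $m_0+2(k-1)=\dim N+1$. This submanifold lies in the image of the analytic map $(y,a)\mapsto ya$, defined for unit vectors $y\in T$ and $a\in\im\HH$. The domain also has dimension $\dim N+1$. So the preimage of $\nu$ has positive measure, and it is the whole domain.

Hence $T$ is totally real, and $\dim N\le m$. By \eqref{ineq}, $N$ is open in $\R H^m$, and $\nu=\R^m\otimes\im\HH$. By \eqref{block}, the nonzero eigenvalues of $A_\eta$ are $\pm\sqrt{-1}$ times the nonzero singular values of $\eta$. Taking $\eta$ generic gives $k=\min(m,3)$. Write $e=co+Y$ with $Y\perp o$. The singular values of $\hat Y(x)$ are constant, so $M$ lies in an orbit of $SO_0(m,1)\times Sp(1)$. All orbits have codimension at least $k$, so $M$ is open in this one. This is (I)(d), and the proof of Theorem \ref{main} is complete. \qed

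\section{Proof of Theorem \ref{flow}}\label{pf2}

As in \cite{LT1,LY}, we pass to the flow in the flat space. Put $\tilde n=\dim\wt M$. The mean curvature vector of $\hat X(\wt M)$ in $V$ is $-\nabla\log|\vartheta|$. Let $X(s)$ solve
\[ X'=-\sum_\alpha\frac{m_\alpha\,\alpha}{\ip\alpha X},\qquad X(0)=e . \]
The normal holonomy preserves $e$ and $\vartheta$, so the fields $\hat X(s)$ are globally defined. We have $\ip XX=-1-2\tilde ns$, and
\[ f(\pi x,t)=\pi\big(e^{-\tilde nt}\hat X(s)(x)\big),\qquad s=\frac{e^{2\tilde nt}-1}{2\tilde n}, \]
is a MCF of $M$. The limit $t\to-\infty$ corresponds to $s\to s_*=-1/(2\tilde n)$.

In types (I) and (II), write $X=co+Y$ with $Y\perp o$. Let $\vartheta_0(Y)$ be the absolute value of the factor of $\vartheta$ given by the spacelike roots. Then
\begin{equation}\label{ode}
Y'=-\nabla\log\vartheta_0-Z,\qquad Z=\sum\frac{m_\alpha\ip{w_\alpha}Yw_\alpha}{c^2+\ip{w_\alpha}Y^2},\qquad c'=\sum\frac{m_\alpha c}{c^2+\ip{w_\alpha}Y^2},
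\end{equation}
where the sums are over the timelike roots.

In type (III), the proof of Lemma \ref{examples} shows that the roots are $p$ and the $Y_u$ for the curvature normals $u$ of $M_2$. Let $Y$ be the component of $X$ in the span of all the $Y_u$. It satisfies the first equation of \eqref{ode} with $Z=0$. The other component of $X$ moves with constant velocity in the direction of $p$.

In all types, $(|Y|^2)'\le-2\deg\vartheta_0$. There are no spacelike roots exactly when $M$ has type (II) or (III) and $M_2$ is a point.

{\it Part (1).} Here $\deg\vartheta_0>0$, so the solution exists only for a finite positive time. Up to that time $X$ and $Z$ are bounded. By Lemma \ref{refl}, the reflections in the spacelike roots generate a finite group. If $P$ is an invariant polynomial, then $\ip{\nabla P}{\nabla\log\vartheta_0}$ is a polynomial, so $P(Y)$ has bounded derivative. Invariant polynomials separate the points of a closed chamber. Hence $X$ converges. By maximality the limit lies on a wall, so it defines a focal submanifold.

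{\it Parts (2) and (3).} The solution exists for all $s>0$. In type (II), $Y$ is constant and $c\to\infty$, so $f(\cdot,t)$ converges to $\pi\circ\hat o$, whose image is $W_\fw$. There $B_\eta\ne0$ and $A_\eta$ is nilpotent. By \eqref{block}, $W_\fw$ is minimal and not totally geodesic. In type (III), the line through $X$ converges to the line through $p$.

{\it Part (4).} If $e=o$, there are no spacelike roots, and $M=W_\fw$ with $\fw^\perp$ totally real. Exclude this case. In types (I) and (II), for $s_*\le s\le0$ we have
\[ 0<|Y(0)|\le|Y|\le c\le c(0). \]
In type (III), $|Y|^2$ is affine in $s$. So in all types $X$ and $Z$ are bounded, and $\ip\alpha X$ stays away from $0$ for the roots which are not spacelike. Moreover
\[ (\log\vartheta_0)'=-|\nabla\log\vartheta_0|^2-\ip{\nabla\log\vartheta_0}Z\le|Z|^2/4 , \]
so $\vartheta_0$ stays away from $0$ as $s$ decreases. Thus the solution extends to $s_*$, and the flow is ancient.

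The vector $X_*=X(s_*)$ is null and $\vartheta(X_*)\ne0$. Hence $f(\pi x,t)$ converges to the ideal point $\hat X_*(x)\F$. In particular $M$ is not minimal. The differential $L_{X_*}$ of $\hat X_*$ is an automorphism of $T\wt M$, and it maps the vertical space onto $\hat X_*\F\cap T\wt M$. So the limit map is an immersion of $M$. \qed

\end{document}
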